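\documentclass[10pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}\newcommand{\DD}{\mathbb D}
\newcommand{\p}{\partial}\newcommand{\eps}{\varepsilon}\newcommand{\lam}{\lambda}\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cW}{\mathcal W}\newcommand{\cN}{\mathcal N}
\newcommand{\bM}{\mathbf M}\newcommand{\bR}{\mathbf R}\newcommand{\bS}{\mathbb S}\newcommand{\fa}{\mathfrak a}\newcommand{\fh}{\mathfrak h}\newcommand{\fp}{\mathfrak p}
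\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dive}{div}\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\textbf{On the Small Alfv\'en Number Limit of Compressible MHD\\ and the Formation of Syrovatski\u{\i}'s Current Sheets}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Syrovatski\u{\i} predicted in 1971 that the neutral lines of a strong frozen-in magnetic field turn into current sheets when the plasma is slowly deformed. We derive this picture from three-dimensional compressible magnetohydrodynamics (MHD) without resistivity, in a cylinder with a moving line-tied wall. The initial data are smooth. As the Alfv\'en number, the gas pressure and the viscosity (if any) tend to zero, the magnetic field of every finite-energy solution without reconnection converges strongly, with a power rate, to a potential field with one current sheet at each neutral line. For quadrupolar fields the result is global in time and allows arbitrarily large deformations. The proof relies on a calibration of the magnetic energy and on a quasiconformal velocity field which opens the sheet with a subcritical strain.
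\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A current sheet is a surface across which a tangential magnetic field jumps. Such sheets are believed to store the energy that is released in solar flares. Their formation is usually explained by a mechanism due to Dungey \cite{Dun}, Green \cite{Green} and Syrovatski\u{\i} \cite{Syr}: when a strongly magnetized perfect conductor is slowly deformed, each X-type neutral line should flatten into a sheet. This paper derives that mechanism from the equations of motion.

Let $D\subset\R^2=\C$ be a smooth, bounded, simply connected domain and write $x=(x',x_3)$. Let $w(t,x')$ be a smooth planar vector field with a globally defined flow $\Phi_t$. The plasma occupies $\Om(t):=D(t)\times\T$, where $D(t):=\Phi_t(D)$ and $\T=\R/\mathbb Z$, and obeys
\begin{equation}\label{MHD}
\begin{cases}
\p_t\rho+\dive(\rho u)=0&\text{in }\Om(t),\\
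\eps^2\rho D_tu-B\cdot\nabla B+\nabla(p+\frac12|B|^2)=0&\text{in }\Om(t),\\
\p_tB=\curl(u\times B),\quad \dive B=0&\text{in }\Om(t),\\
D_t(p/\rho^\gamma)=0&\text{in }\Om(t),\\
u=w&\text{on }\p\Om(t).
\end{cases}
\end{equation}
Here $\rho,u,p,B$ are the density, velocity, gas pressure and magnetic field, $D_t:=\p_t+u\cdot\nabla$, and $1<\gamma\le4$. Across shocks the fourth equation is replaced by conservation of total energy. The \emph{Alfv\'en number} $\eps$ is the ratio of the wall speed to the Alfv\'en speed. The boundary condition ties the feet of the field lines to the wall. The \emph{strong-field regime} is the regime in which $\eps$ and $p$ are both small.

We also allow a viscous force of size $\nu\ge0$, associated with the form
\[
\fa(u,\psi):=\sum_{l=1}^m\int_{\Om(t)}\nabla^lu:\nabla^l\psi\dd x,\qquad m\ge1\text{ fixed}.
\]
Thus $\nu=0$ is ideal MHD, and $m=1$ adds $-\nu\Delta u$ to the momentum equation. There is no resistivity.

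\subsection{Formulation of the limit problem}
\subsubsection{The vacuum field and its neutral lines}
Let $A_0\in C^\infty(\overline D)$ be harmonic and let $g:=A_0|_{\p D}$. The field $\nabla^\perp A_0:=(-\p_2A_0,\p_1A_0,0)$ carries no current. We make the following generic assumption.
\begin{itemize}
\item[(H1)] $\nabla A_0\neq0$ on $\p D$. The critical points $z_1,\dots,z_N$ of $A_0$ ($N\geq1$) are non-degenerate. The values $\alpha_j:=A_0(z_j)$ are distinct and are regular values of $g$.
\end{itemize}
The wall carries the flux function $g_t:=g\circ\Phi_t^{-1}$. The \emph{vacuum potential} $A^v(t)$ is the harmonic extension of $g_t$ to $D(t)$. For small $t$ it has a critical point near $z_j$, whose critical value we call $\alpha_j+f_j(t)$. The number $f_j(t)$ is the flux that would have to reconnect for the field to stay current-free. We assume that it does not vanish.
\begin{itemize}
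\item[(H2)] There is an integer $k\ge1$ such that $f_j(t)=E_jt^k+O(t^{k+1})$ with $E_j\ne0$ for all $j$.
\end{itemize}
Generically $k=1$. Then $E_j$ is the vacuum electric field on the neutral line, and $E_j\ne0$ is Syrovatski\u{\i}'s criterion.

\subsubsection{Potential fields with current sheets}
For $\lam\in\R$ let $\Gamma_\lam$ be the segment joining $\pm\sqrt{-\lam}$. Let $R_\lam(z)=\sqrt{z^2+\lam}$ be the branch on $\C\setminus\Gamma_\lam$ with $R_\lam\sim z$ at infinity. Green's model potential is
\begin{equation}\label{model}
\cA_\lam(z):=\re(zR_\lam)+\lam\log\frac{|z+R_\lam|}{\sqrt{|\lam|}},\qquad \cA_0(z):=\re z^2 .
\end{equation}
It satisfies $\p_z\cA_\lam=R_\lam$ and $\cA_\lam(z)=\lam\cA_1(z/\sqrt\lam)$ for either sign of $\lam$. It is continuous, vanishes on $\Gamma_\lam$ and is harmonic elsewhere. The measure $\Delta\cA_\lam$ has one sign and total mass $2\pi\lam$. In the coordinates $z=\sinh\frac{s+i\beta}2$, $s>0$, $\beta\in\R/4\pi\mathbb Z$, we have
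\begin{equation}\label{elliptic}
\cA_1=\tfrac12(s+\sinh s\cos\beta).
\end{equation}
So the zero set of $\cA_\lam$ consists of $\Gamma_\lam$ and four curves running from its ends to infinity. Its complement consists of four simply connected \emph{sectors} $Q_1,\dots,Q_4$, numbered counterclockwise starting from the one that contains large positive $z$.

\begin{defn}\label{def sheet}
A \emph{Syrovatski\u{\i} potential} at time $t$ is a function $A\in C(\overline{D(t)})$, equal to $g_t$ on $\p D(t)$, with the following properties. There are disjoint open sets $O_j\subset D(t)$, conformal maps $h_j:O_j\to\C$ and numbers $\lam_j\in\R$ such that
\[
\Gamma_{\lam_j}\subset h_j(O_j),\qquad A=\alpha_j+\cA_{\lam_j}\circ h_j\ \text{ in }O_j,\qquad 1\le j\le N.
\]
Outside the \emph{sheets} $\Sigma_j:=h_j^{-1}(\Gamma_{\lam_j})$, the function $A$ is harmonic and has no critical point up to the wall.
\end{defn}
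When $\lam_j\neq0$, the field $B_*:=\nabla^\perp A$ is tangent to $\Sigma_j\times\T$ and has opposite values on its two sides. This surface is a tangential discontinuity in pressure balance and carries the current $2\pi\lam_j$.

Four level curves of $A$ issue from $\Sigma_j$. They meet no other sheet, because the $\alpha_j$ are distinct. They cannot return to $\Sigma_j$, because $A$ obeys the maximum principle ($A-\alpha_l$ takes both signs near an end of $\Sigma_l$). So they reach the wall, transversally by (H1). Together with $\Sigma_j$ they form the \emph{separatrix} $\cG_j$. The separatrices cut $D(t)$ into $3N+1$ simply connected Lipschitz \emph{cells} $D_i$. The \emph{footprint} of a cell is the part of its boundary that lies on the wall. Let $I_i$ be the footprints of the cells of $A_0$. We call $A$ \emph{compatible} if the footprints of its cells are the sets $\Phi_t(I_i)$.

\subsubsection{Solutions without reconnection}
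The initial data $\rho_0>0$, $p_0>0$, $u_0$ are smooth, with $\int\rho_0\le1$. The initial field $B_0$ is $\nabla^\perp A_0$, or more generally its frozen-in image under a smooth diffeomorphism of $\overline{\Om(0)}$ fixing the wall pointwise. The data may depend on $\eps$ and on $x_3$. Our only small parameter is
\begin{equation}\label{delta}
\delta:=\eps^2+\nu+\int_{\Om(0)}\eps^2\rho_0|u_0|^2+p_0+|B_0-\nabla^\perp A_0|^2\dd x.
\end{equation}

Solutions of \eqref{MHD} cannot be expected to stay smooth over the $O(1/\eps)$ Alfv\'en times that we consider. We therefore work in a wide class, modelled on dissipative solutions of the Euler equations \cite{BDS,BFH}. The quantities $p$ and $B\otimes B$ are replaced by measures $P$ and $\bM$, and a Reynolds stress $\bR$ is allowed. For a smooth vector field $U$ put
\begin{gather*}
H_U:=\int\frac{\eps^2}2\rho|u-U|^2\dd x+\frac12\int\dd\tr\bR+\frac1{\gamma-1}\int\dd P,\qquad K_U:=H_U+\frac12\int\dd\tr\bM,\\
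\Pi:=\bR+(P+\tfrac12\tr\bM)I-\bM .
\end{gather*}

\begin{defn}\label{def sol}
A \emph{non-reconnecting solution} on $(0,T)$ consists of functions $\rho\ge0$, $u$, $B=\sum_{i=1}^{3N+1}B_i$, a measure $P\ge0$, and positive semidefinite matrix measures $\bR,\bM$ on $\overline{\Om(t)}$, all measurable in $t$. We require $\int\rho\le1$, $K_w\in L^\infty(0,T)$, $u-w\in L^2_t(H^m\cap H^1_0)$ if $\nu>0$, and the following.
\begin{itemize}
\item[(a)] (Mass and momentum.) For all smooth $\varphi$, and all smooth $\psi$ vanishing on the wall, in $\mathcal D'(0,T)$,
\[
\ddt\int\rho\varphi=\int\rho D_t\varphi,\qquad \eps^2\ddt\int\rho u\cdot\psi=\eps^2\int\rho u\cdot D_t\psi+\int\nabla\psi:\mathrm d\Pi-\nu\fa(u,\psi).
\]
\item[(b)] (Energy.) $K_w(0+)$ does not exceed the value computed from the data, and for $U=w$, in $\mathcal D'(0,T)$,
\begin{equation}\label{energy}
\ddt K_U\le-\int\nabla U:\mathrm d\Pi-\eps^2\int\rho(u-U)\cdot D_tU-\nu\fa(u,u-U).
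\end{equation}
\item[(c)] (No flux passes between cells.) For a.e.\ $t$, all Lipschitz $\varphi$ and all signs $\sigma_i=\pm1$,
\begin{equation}\label{flux}
\int_{\Om(t)}B_i\cdot\nabla\varphi\dd x=\int_{I_i\times\T}(\varphi\circ\Phi_t)\,B_0\cdot n\dd S,\qquad \bM\ge\Big(\sum_i\sigma_iB_i\Big)\otimes\Big(\sum_i\sigma_iB_i\Big)\dd x.
\end{equation}
\end{itemize}
\end{defn}
A classical solution of \eqref{MHD} belongs to this class, with $\bR=0$, $P=p\dd x$ and $\bM=B\otimes B\dd x$. One takes for $B_i$ the restriction of $B$ to the material volume which initially holds the $i$-th flux cell, and (c) is then Alfv\'en's theorem. The same holds for a piecewise smooth solution with shocks whose flow is bi-Lipschitz. Condition (c) is the only consequence of the induction equation that we keep.

\subsection{An overview of previous results}
The mathematical theory of current-vortex sheets starts from data that already contain the sheet. Local well-posedness under stability conditions is due to Chen-Wang \cite{CW} and Trakhinin \cite{Tra} for compressible flows, and to Sun-Wang-Zhang \cite{SWZ} for incompressible flows. J.~Zhang \cite{Z1,Z2} treated surface tension and proved the incompressible and zero-surface-tension limits by uniform high-order estimates. He points out in \cite{Z2} that singular limits of ideal MHD, among them the small Alfv\'en number limit, are poorly understood in the presence of boundaries. That remark is our starting point. Vortex sheets have also been obtained as limits of smooth Euler flows whose initial vorticity already concentrates on a surface \cite{EFM}.

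The known results on the small Alfv\'en number limit follow Klainerman-Majda \cite{KM}; see Cheng-Ju-Schochet \cite{CJS} and the references there. The large part of the field is a constant vector, the solutions are uniformly bounded in Sobolev spaces, and the limit is smooth.

For fields with neutral lines, Syrovatski\u{\i} \cite{Syr} set $\eps=0$ formally. He observed that the vacuum field violates flux freezing, and introduced cuts in the complex plane. The resulting static models were developed by Priest-Raadu \cite{PR}, Aly-Amari \cite{AA} and many others; see \cite{BV} for the associated Riemann-Hilbert problems. Aly and Amari studied general properties of these singular equilibria and their quasi-static evolution in quadrupolar fields. Theirs is the closest earlier work on our limit object. That an equilibrium should minimize the energy under the frozen-in constraint is the principle of Kruskal-Kulsrud \cite{KK} and Moffatt \cite{Mof}. These works assume that the plasma follows, or relaxes to, the equilibrium. Dynamical evidence comes from collapsing solutions of infinite energy \cite{IS}, and there is numerical evidence from relaxation methods \cite{PH,ZHQB}. To our knowledge, the sheets have not previously been derived from the evolution equations.

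\subsection{Our goals}
We aim to prove the following.
\begin{itemize}
\item The small Alfv\'en number limit exists for fields with neutral lines. It contains current sheets for small $t>0$, although the data are smooth.
\item The dynamics selects one sheet. Syrovatski\u{\i}'s family of solutions includes sheets with reverse currents and unbounded fields at the edges. The limit is the bounded one, with two Y-type edges.
\item For quadrupolar fields this description holds for all time, including when the sheet closes and opens again.
\end{itemize}

\subsection{Main results}
\subsubsection{Existence of global solutions}
We first record that the class of Definition \ref{def sol} is not empty. The proof is standard and is given in Appendix \ref{app}.
\begin{prop}\label{prop exist}
Fix $\eps>0$, $T>0$ and initial data as above. If $\nu>0$ and $m=3$, there is a non-reconnecting solution on $(0,T)$ with $\bR=0$, $P=p\dd x$ and $\bM=B\otimes B\dd x$. Its flow consists of $C^1$ diffeomorphisms, and it satisfies all the equations of the viscous system weakly. If $\nu=0$, there is a non-reconnecting solution which is a weak limit of these as the viscosity vanishes.
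\end{prop}

\subsubsection{Main result 1: Formation of current sheets}
\begin{thm}[\textbf{The strong-field limit}]\label{thm local}
Assume (H1) and (H2). There is $T>0$, depending only on $A_0$ and $w$, such that the following holds.
\begin{enumerate}
\item For each $t\in[0,T]$ there is a unique compatible Syrovatski\u{\i} potential $A(t)$, and all $\lam_j(t)\neq0$ for $t>0$. If $\pm b_j$ are the eigenvalues of $\nabla^2A_0(z_j)$, $b_j>0$, then as $t\to0^+$ the current and the length of $\Sigma_j(t)$ satisfy
\begin{equation}\label{asymp}
2\pi\lam_j(t)\sim\frac{4\pi E_jt^k}{k\log(1/t)},\qquad |\Sigma_j(t)|\sim4\Big(\frac{|E_j|t^k}{kb_j\log(1/t)}\Big)^{1/2}.
\end{equation}
\item Let $B_*:=\nabla^\perp A$. There are $C,\theta>0$, depending only on $A_0,w,T,\gamma,m$, such that every non-reconnecting solution with $\delta\le1$ satisfies
\begin{equation}\label{main}
\|B(t)-B_*(t)\|^2_{L^2(\Om(t))}+\int\dd\tr(\bM-B\otimes B)(t)+H_w(t)\le C\delta^{\theta}\qquad\text{for a.e. }t\in(0,T).
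\end{equation}
\end{enumerate}
\end{thm}
A solution defined only on a shorter interval satisfies \eqref{main} on that interval, with the same constants.

\begin{cor}[\textbf{Concentration of the current}]\label{cor}
As $\delta\to0$, $\curl B$ converges in $L^\infty_tH^{-1}$ to the surface current $(\Delta A)e_3$. For each $t_1>0$ and all small $\delta$ we have $\|\curl B(t)\|_{L^2}\ge c(t_1)\delta^{-\theta/2}$ for a.e.\ $t\in(t_1,T)$.
\end{cor}
So no uniform $H^1$ estimate holds on any fixed time interval, even when $B_0=\nabla^\perp A_0$ and the plasma starts from rest.

\subsubsection{Main result 2: The global-in-time limit for quadrupolar fields}
We call $A_0$ \emph{quadrupolar} if (H1) holds with $N=1$ and $g$ has exactly four critical points. Then $g_t=\alpha_1$ at exactly four points. Hence an interior critical point of $A^v(t_0)$ at the level $\alpha_1$ is non-degenerate, and the critical value $\alpha_1+f_1(t)$ is defined for $t$ near $t_0$. We assume:
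\begin{itemize}
\item[(H3)] At each such time $t_0\ge0$, the function $f_1$ vanishes to finite order.
\end{itemize}
\begin{thm}[\textbf{Arbitrarily large deformations}]\label{thm global}
Let $A_0$ be quadrupolar. For every wall motion $w$ and every $t\ge0$ there is a unique compatible Syrovatski\u{\i} potential $A(t)$. If (H3) holds, then $\lam_1(t)\ne0$ outside a discrete set of times, and \eqref{main} holds for every $T<\infty$.
\end{thm}
For example, let $D$ be the unit disc, $A_0=x_1^2-x_2^2$ and $w=(x_1,-x_2)$. Then $A^v=(x_1^2-x_2^2)/\cosh2t-\tanh2t$. So (H3) holds and the sheet is present for all $t>0$.

\begin{rmk}[Scope]
The theorems identify the limit of the magnetic field, but not the limits of $u$ or $\rho$. They do not assert that a singularity forms for fixed $\eps$. For $\nu=0$ they apply to every solution in the class, while global existence is obtained only with the defect measures allowed. For $\nu>0$ and $m=3$ they apply to global solutions without defects. The exponent $\theta$ is not optimized.
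\end{rmk}

\noindent\textbf{List of Notations:}
\begin{itemize}
\item A \emph{planar} field is $U=(U_1(t,x'),U_2(t,x'),0)$, identified with $U_1+iU_2$. Its curl is $\p_1U_2-\p_2U_1$, and $\bar\p:=\frac12(\p_1+i\p_2)$.
\item $\bS_U:=\frac12(\nabla U+\nabla U^\top)-\frac12(\dive U)I_3$. For planar $U$ its eigenvalues are $\pm|\bar\p U|$ and $-\frac12\dive U$.
\item $\Lambda(U):=\max\{2\|\bar\p U\|_\infty+d,\,3d\}$, where $d:=\sup\max\{-\dive U,0\}$.
\item $\cN(U):=\|U\|_\infty^2+\|\p_tU+U\cdot\nabla U\|^2_\infty+\|U\|_{H^m}^2$.
\item $\|\cdot\|$ is the $L^2$ norm. Constants in $\lesssim$ depend only on $A_0,w,T,\gamma,m$.
\end{itemize}

\section{Strategy of the proof}
By Corollary \ref{cor}, the method of uniform Sobolev estimates is not available. We estimate instead the excess energy
\begin{equation}\label{excess}
\cE_U:=H_U+\cD,\qquad \cD:=\frac12\int\dd\tr\bM-\cW,\qquad\cW:=\frac12\|B_*\|^2,
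\end{equation}
in the spirit of Dafermos' relative entropy \cite{Daf}. There are two difficulties.

\subsection{A relative energy around a discontinuous field}
The usual argument needs a Lipschitz reference field. Here $\curl B_*$ is a measure, and the term linear in $B-B_*$ cannot be integrated by parts. Condition (c) takes the place of that step. It implies that $B_*$ minimizes $\int B\cdot MB$ for \emph{every} matrix field $M\ge0$ such that $MB_*$ is curl-free in each cell. For planar fields and $M=I$ this is a form of the length-area principle for quadratic differentials \cite{HM,Str}; note that $(\p_zA)^2\mathrm dz^2$ is holomorphic.

Suppose that $A$ is transported by a smooth velocity $u_*$. Then $M=\Lambda(u_*)I-2\bS_{u_*}$ is such a matrix field, and we obtain $\ddt\cE\le(\Lambda(u_*)+1)\cE+O(\delta)$.

\subsection{The birth of a sheet}
No homeomorphism turns an X-point into two Y-points, so $\Lambda(u_*)$ cannot be integrable at $t=0$. At best $\Lambda\approx c\lam'/\lam\approx ck/t$, and an excess present at time $\tau$ may be amplified by $\tau^{-ck}$. On the other hand, comparison with the vacuum field gives $\cE(\tau)\lesssim\tau^{2k}+\delta$. The proof therefore closes if $c<2$.

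Only the component of $u_*$ across the field lines is prescribed. We choose the other component so that the flow is a Teichm\"uller stretch along the field lines, for which $2|\bar\p u_*|=\lam'/\lam$. After estimating its divergence and making logarithmic cut-offs, we reach $c=3/2$.

\section{Construction of the current sheets}
Put $\ell(\lam):=\frac\lam2\log\frac1{|\lam|}$ and $G_\lam:=\re(zR_\lam)+\lam\log|z+R_\lam|$, so that $\cA_\lam=\ell(\lam)+G_\lam$. The function $G_\lam(z)$ is real-analytic in $(\lam,z)$ for $z\notin\Gamma_\lam$, including at $\lam=0$. We first treat the singular constant $\ell(\lam)$ as a free unknown $\mu$. Afterwards we solve $\mu=\ell(\lam)$ with the next lemma.

\begin{lem}\label{lem lambda}
Let $\mu(t,\lam)\in\R^N$ be smooth near $(t_0,0)\in\R\times\R^N$, with $\mu(t_0,0)=0$. For $t$ near $t_0$ the system $\ell(\lam_j)=\mu_j(t,\lam)$ has a unique small solution $\lam(t)$, and it is $C^1$. Suppose that $\mu_j(t,0)\sim E_j(t-t_0)^k$ with $E_j\neq0$ for all $j$. Then $\lam$ is smooth for $t\ne t_0$, and as $t\to t_0$,
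\begin{equation}\label{lam}
\ell(\lam_j)\sim E_j(t-t_0)^k,\qquad\frac{\lam_j'}{\lam_j}\sim\frac k{t-t_0},\qquad |\lam_j|^{-1}+|\lam_j''|\lesssim|t-t_0|^{-k-1}.
\end{equation}
\end{lem}
\begin{proof}
The inverse $\ell^{-1}$ is $C^1$ near $0$, with derivative $0$ at $0$. So the implicit function theorem applies in the unknowns $y_j=\ell(\lam_j)$, and $|\lam|=o(|y|)$, $|\lam'|=o(|y'|)$. With $f=\mu(\cdot,0)$ we have $y=f+O(|\lam|)$ and $y'=f'+O(|\lam|+|\lam'|)$. Hence $y_j\sim f_j$ and $y_j'\sim f_j'$. The second relation in \eqref{lam} follows from $\ell(\lam)/(\lam\ell'(\lam))\to1$. For the third, use the first, differentiate the system twice and note that $\ell''(\lam)=-1/(2\lam)$.
\end{proof}

The aim of this section is the following statement.
\begin{prop}\label{prop family}
Under the hypotheses of Theorem \ref{thm local} with $T$ small, or those of Theorem \ref{thm global} including (H3) with any $T$, there are a continuous family of compatible Syrovatski\u{\i} potentials $A(t)$, $0\le t\le T$, with $A(0)=A_0$, and a finite set $Z\ni0$ with the following properties.
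\begin{enumerate}
\item For $t\notin Z$, all $\lam_j\neq0$ and $\lam_j,h_j$ depend smoothly on $t$. Off the sheets, $A$ is smooth in $(t,x')$ up to the wall.
\item Near each $t_0\in Z$, $\lam$ is $C^1$ and satisfies \eqref{lam} for some $k$, and $f_j\sim E_j(t-t_0)^k$. The maps $h_j$, and the function $A$ away from the neutral points, are the values at $\lam=\lam(t)$ of smooth functions $\fh_j(t,\lam,x')$ and $\mathfrak A(t,\lam,x')$. In $O_j$ we have $A^v=\alpha_j+f_j+\re\fh_j(t,0,\cdot)^2$.
\end{enumerate}
\end{prop}

\subsection{Short time and several neutral lines}
Choose small disjoint discs $O_j\ni z_j$. Near $\overline{O_j}$ we can write $A_0=\alpha_j+\re(h_j^0)^2$ with $h_j^0$ conformal. Let $X_j$ be the space of functions holomorphic in $O_j$ and $C^{1,1/2}$ on its closure. For $h_j\in X_j$ near $h_j^0$ and small $\mu,\lam,t$, define
\[
\mathfrak A:=\alpha_j+\mu_j+G_{\lam_j}\circ h_j\quad\text{in }\overline{O_j}.
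\]
Extend $\mathfrak A$ continuously and harmonically to $D(t)\setminus\bigcup\overline{O_j}$, with the value $g_t$ on the wall. Let $\mathcal F(h,\mu,\lam,t)\in\prod_jC^{1/2}(\p O_j)$ be the jump of its normal derivative across the circles $\p O_j$. The map $\mathcal F$ is smooth. This follows from the Schauder estimates after pulling back by diffeomorphisms equal to $\Phi_t$ near the wall and to the identity near the discs. Also $\mathcal F(h^0,0,0,0)=0$.

The derivative in $(h,\mu)$ at this point is the composition of two maps. The first is
\[
(\dot h_j,\dot\mu_j)\mapsto\big(\dot\mu_j+2\re(h_j^0\dot h_j)\big)\big|_{\p O_j}\in C^{1,1/2}(\p O_j).
\]
It is bijective because $h^0_j$ has exactly one zero, which is simple. The second sends data on $\bigcup\p O_j$ to the jump of the normal derivative of their harmonic extension vanishing on $\p D$. It is bijective because, up to sign, its inverse is the single layer potential of the Green function of $D$.

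The implicit function theorem gives smooth solutions $\fh_j(t,\lam)$, $\mu_j(t,\lam)$ of $\mathcal F=0$. For these, $\mathfrak A$ is harmonic across the circles. At $\lam=0$ it equals $A^v(t)$, so $\mu_j(t,0)=f_j(t)$. Let $\lam(t)$ be given by Lemma \ref{lem lambda} and set $A(t):=\mathfrak A(t,\lam(t))$. By $C^1$-closeness to $h^0_j$ and $A_0$, the maps $h_j$ are conformal and $A$ has no critical points outside the discs. So $A(t)$ is a Syrovatski\u{\i} potential.

The ends of $\cG_j$ move continuously within the finite set $\{g_t=\alpha_j\}$. They are therefore carried by $\Phi_t$, and $A(t)$ is compatible. This proves Proposition \ref{prop family} in the first case, with $Z=\{0\}$. Finally, \eqref{asymp} follows from \eqref{lam}, since $|\Sigma_j|\sim2|\lam_j|^{1/2}/|(h_j^0)'(z_j)|$ and $b_j=2|(h_j^0)'(z_j)|^2$.

\subsection{Global continuation for quadrupolar fields}
We normalize $\alpha_1=0$, drop the index $j$, and construct $h$ on the whole domain. Using Riemann maps that depend smoothly on $t$, we replace $D(t)$ by the unit disc $\DD$. By Rolle's theorem, $g_t$ has exactly four zeros, and each of the four open arcs $J_i$ between them contains one critical point of $g_t$. Let $X$ be the space of functions holomorphic in $\DD$ and $C^{1,1/2}$ on $\overline\DD$. We call $(h,\lam)\in X\times\R$ \emph{admissible} at time $t$ if
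\begin{equation}\label{adm}
\cA_\lam\circ h=g_t\text{ on }\p\DD,\qquad h'\ne0\text{ on }\overline\DD,\qquad h(\p\DD)\cap\Gamma_\lam=\emptyset,\qquad h(J_i)\subset Q_i .
\end{equation}

\subsubsection*{Step 1: Admissible pairs give compatible potentials}
The curve $h(\p\DD)$ passes through $Q_1,\dots,Q_4$ in turn and so winds once around $\Gamma_\lam$. Hence $\Gamma_\lam\subset h(\DD)$.

Let $c\ne0$ be a regular value of $g$. A component of $\{\cA_\lam=c\}$ lies in one sector and goes to infinity at both ends. The curve $h(\p\DD)$ crosses it at most twice, transversally. So the winding number of $h(\p\DD)$ about the points of this component is at most one. Thus $h$ takes a dense set of values at most once. Being open, $h$ is injective in $\DD$.

It follows that $A=\cA_\lam\circ h$ is a Syrovatski\u{\i} potential. Its separatrix ends at the four zeros of $g_t$, so it is compatible, and its cells are the sets $h^{-1}(Q_i)$.

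At $t=0$ write $A_0=\re F_0$ with $F_0$ holomorphic and $F_0(z_1)=0$. The zero set of $A_0$ is the separatrix, and $\im F_0$ is strictly monotone along each of its four branches. So the double zero $z_1$ is the only zero of $F_0$ in $\overline\DD$. With the arcs suitably numbered, $(\sqrt{F_0},0)$ is admissible.

\subsubsection*{Step 2: Local continuation}
The last three conditions in \eqref{adm} persist for nearby solutions of the first. We show that the first has a locally unique continuous branch of solutions through each admissible pair.

Suppose $\lam=0$. We solve $\mu+G_\lam\circ h=g_t$ for $(h,\mu)$ as smooth functions of $(t,\lam)$. This is possible because $(\dot h,\dot\mu)\mapsto\dot\mu+2\re(h\dot h)$ is bijective, as above. Then we apply Lemma \ref{lem lambda}.

Suppose $\lam\ne0$, and put $L:=\log|z+R_1|$. The derivative of $\cA_\lam\circ h$ in $(h,\lam)$ is the boundary value of
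\[
v=2\re\big(R_\lam(h)\dot h\big)+\dot\lam\,L(h/\sqrt\lam).
\]
If $b\ne0$ has winding number $n$ on $\p\DD$, the Riemann-Hilbert operator $\dot h\mapsto\re(b\dot h)$ from $X$ to $C^{1,1/2}(\p\DD)$ is Fredholm of index $1-2n$ \cite{Gak}. Here $n=1$, so the derivative has index $0$. It suffices to prove that it is injective.

Let $v=0$ on $\p\DD$. The harmonic continuation of $v$ across the sheet is $-v$, and $v$ vanishes at the ends of the sheet. So $|v|$ is continuous and subharmonic in $\DD$, and $v\equiv0$. The flux of $\nabla v$ through a curve around the sheet is $2\pi\dot\lam$, so $\dot\lam=0$. Then $R_\lam(h)\dot h$ is a constant that vanishes at the ends of the sheet, so $\dot h=0$. The branch therefore exists and is smooth.

\subsubsection*{Step 3: The sheet stays away from the wall}
Let $(h_n,\lam_n)$ be admissible at times $t_n\to t_*<\infty$. We pass to subsequences freely and write $A_n:=\cA_{\lam_n}\circ h_n$, $g_n:=g_{t_n}$ and $g_*:=g_{t_*}$. The holomorphic function
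\[
q_n:=(2\p_zA_n)^2=4(h_n^2+\lam_n)(h_n')^2
\]
has exactly two zeros $\xi_{1,n},\xi_{2,n}$ in $\overline\DD$, counted with multiplicity. They lie in $\DD$, and we may assume $\xi_{l,n}\to\xi_l\in\overline\DD$. Put
\[
\fp_n:=(z-\xi_{1,n})(z-\xi_{2,n}),\qquad \fp_n^*:=(1-\bar\xi_{1,n}z)(1-\bar\xi_{2,n}z).
\]
Then $q_n=\fp_n\fp_n^*F_n^2$, with $F_n$ holomorphic and free of zeros. On $\p\DD$ we have $\fp_n\fp_n^*=z^2|\fp_n|^2$, so $2\p_zA_n=z|\fp_n|F_n$ for a suitable choice of the sign of $F_n$. Differentiating the boundary condition in the angle gives
\begin{equation}\label{RH}
\re(iz^2F_n)=g_n'/|\fp_n|\quad\text{on }\p\DD.
\end{equation}
Since $z^2F_n$ vanishes to second order at $0$,
\begin{equation}\label{moment}
\int_{\p\DD}g_n'\,\frac{\omega}{|\fp_n|}=0\quad\text{for every trigonometric polynomial $\omega$ of degree at most one}.
\end{equation}

We claim that $\xi_1,\xi_2\in\DD$. First let $\zeta\in J_i$ be a critical point of $g_*$. We use a barrier familiar from segregation problems \cite{CTV}. The function equal to $|A_n|$ in the $i$-th cell and to $-|A_n|$ elsewhere is superharmonic. Indeed, away from the ends of the sheet it is locally harmonic, or minus the modulus of a harmonic function. It therefore dominates the Poisson integral of its boundary values, which is positive near $\zeta$ uniformly in $n$. So a fixed neighbourhood of $\zeta$ in $\DD$ lies in the $i$-th cell, and $\xi_l\ne\zeta$.

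Now suppose that $\xi_1\in\p\DD$ and $g_*'(\xi_1)\ne0$. In \eqref{moment} take $\omega=1$ if $\xi_2=\xi_1$, and $\omega=|z-\xi_{2,n}|^2$ otherwise. The weight $\omega/|\fp_n|$ is positive and stays bounded away from $\xi_1$. By Fatou's lemma its integral over any neighbourhood of $\xi_1$ tends to infinity. This contradicts \eqref{moment}, and the claim follows.

\subsubsection*{Step 4: Compactness}
By \eqref{RH}, $iz^2F_n$ is the Schwarz integral of $g_n'/|\fp_n|$. So $F_n\to F$ and $q_n\to q$ in $C^\infty(\overline\DD)$, and $F\not\equiv0$. By Hurwitz's theorem, $F\ne0$ in $\DD$. By \eqref{RH}, $F\neq0$ at the boundary points where $g_*'\ne0$. Near a critical point $\zeta\in J_i$, the maximum principle in the $i$-th cell gives $|A_n|\le|g_*(\zeta)|$. Hopf's lemma, applied to the limit of $A_n$, gives $q(\zeta)\ne0$. Thus $\xi_1,\xi_2$ are the only zeros of $q$ in $\overline\DD$.

The numbers $2\pi\lam_n=\int_{\p\DD}\p_rA_n$ are bounded, so we may assume $\lam_n\to\lam$. Write $h_n=h_n(\xi_{1,n})+c_nk_n$, with $k_n(\xi_{1,n})=0$ and $k_n'(\xi_{1,n})=1$. By Koebe's theorem, $k_n$ converges locally uniformly to a univalent function. Since $h_n(\xi_{1,n})^2=-\lam_n$,
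\[
q_n=4c_n^3\,k_n\,\big(2h_n(\xi_{1,n})+c_nk_n\big)(k_n')^2 .
\]
This excludes both $c_n\to0$ and $c_n\to\infty$. So $h_n$ converges locally uniformly to a univalent $h$, which takes the values $\pm\sqrt{-\lam}$ at $\xi_1,\xi_2$.

By Rouch\'e's theorem and injectivity, $|h_n^2+\lam_n|\ge c>0$ on a fixed annulus $r_0\le|z|\le1$. There the equation $(h_n')^2=q_n/(4(h_n^2+\lam_n))$ bounds in turn $h_n'$, $h_n$, $1/h_n'$ and $h_n''$. Hence $h_n\to h$ in $X$, $h'\ne0$ on $\overline\DD$, $\cA_\lam\circ h=g_*$ and $h(J_i)\subset Q_i$. The four zeros of $g_*$ are sent to the closures of the four unbounded zero curves of $\cA_\lam$, and not to the points $\pm\sqrt{-\lam}$. So $h(\p\DD)$ misses $\Gamma_\lam$, and $(h,\lam)$ is admissible at $t_*$.

By Steps 2 and 4, the branch starting from $(\sqrt{F_0},0)$ continues for all $t\ge0$. Let $Z:=\{t\in[0,T]:\lam(t)=0\}$. At $t_0\in Z$ we have $A(t_0)=A^v(t_0)$, and $\mu(t,0)=f_1(t)$ in Step 2. Under (H3), Lemma \ref{lem lambda} shows that $t_0$ is isolated in $Z$ and that \eqref{lam} holds. Smoothness of $A$ up to the wall follows from elliptic regularity. Proposition \ref{prop family} is proved.

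\section{A velocity field with subcritical strain}
\subsection{The model sheet}
In this subsection we write $\cA=\cA_1$, $R=R_1$ and $L=\log|z+R|$.
\begin{lem}\label{lem W}
There is a smooth $W:\C\to\C$, bounded together with all its derivatives, such that
\begin{equation}\label{W}
W\cdot\nabla\cA=-L\ \text{ off }\Gamma_1,\qquad 2|\bar\p W|\le\tfrac{11}{10},\qquad\dive W\ge-\tfrac25 .
\end{equation}
\end{lem}
\begin{proof}
The equation in \eqref{W} reads $\re(2RW)=-L$.

\emph{Step 1: The Teichm\"uller stretch.} One solution is
\[
W_T:=\frac z2-\frac{\cA}{2R}.
\]
It is real-analytic on $\C\setminus\{\pm i\}$, because $\cA$ and $R$ both change sign when continued across $\Gamma_1$. From $\p_z\cA=R$ we get
\[
\bar\p W_T=-\frac{\bar R}{2R},\qquad\dive W_T=2\re\p_zW_T=\cA\re\frac z{R^3}.
\]
In particular $2|\bar\p W_T|=1$. We claim that $\dive W_T\ge-\frac38$.

Use the coordinates of \eqref{elliptic}, in which $R=\cosh\frac{s+i\beta}2$. Put $C=\cosh s$, $S=\sinh s$ and $y=-\cos\beta$. Then
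\[
\frac zR=\frac{S+i\sin\beta}{C-y},\qquad R^2=\frac{1-Cy+iS\sin\beta}2,\qquad|R|^2=\frac{C-y}2,
\]
and therefore
\[
\dive W_T=\frac{S(s-Sy)(2-Cy-y^2)}{(C-y)^3}=\frac{S^2(y_1-y)(y_2-y)(y+y_2+C)}{(C-y)^3}.
\]
Here $y_1=s/S$, and $y_2$ is the positive root of $y^2+Cy=2$. Both lie in $[\frac2{C+1},1]$. For $y_1$ this follows from $\tanh\frac s2\le\frac s2$, and for $y_2$ from $y_2^2\le y_2$. Hence $(y_1-y)(y_2-y)\ge-\frac14\big(\frac{C-1}{C+1}\big)^2$. Since $|y|\le1$ and $S^2=C^2-1$,
\[
\dive W_T\ge-\frac{(C^2-1)(C+2)}{4(C+1)^2(C-1)}=-\frac{C+2}{4(C+1)}\ge-\frac38 .
\]

\emph{Step 2: Solutions near the ends and near infinity.} Near $\pm i$ let $\zeta_\pm:=\int_{\pm i}^z2R$, so that $\re\zeta_\pm=\cA$. The quotient $\zeta_\pm/(2R)=\frac23(z\mp i)+O(|z\mp i|^2)$ is single-valued and holomorphic. So
\[
W_\pm:=\frac z2-\frac{\zeta_\pm}{2R}
\]
is a holomorphic solution. It satisfies $\dive W_\pm=-\frac13+O(|z\mp i|)$ and $|W_\pm-W_T|\lesssim|z\mp i|$.

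Near infinity we use the solution $W_\infty:=-L/(2R)$. It tends to zero with all its derivatives, and $|W_\infty-W_T|\lesssim|z|$.

\emph{Step 3: Logarithmic cut-offs.} For large $n$ choose smooth functions $\chi_\pm,\chi_\infty$ with values in $[0,1]$ as follows. The function $\chi_\pm$ is $1$ for $|z\mp i|\le e^{-2n}$ and $0$ for $|z\mp i|\ge e^{-n}$, with $|\nabla\chi_\pm|\lesssim(n|z\mp i|)^{-1}$. The function $\chi_\infty$ is $0$ for $|z|\le e^n$ and $1$ for $|z|\ge e^{2n}$, with $|\nabla\chi_\infty|\lesssim(n|z|)^{-1}$. Set
\[
W:=W_T+\sum_{\iota\in\{+,-,\infty\}}\chi_\iota(W_\iota-W_T).
\]
This is a smooth solution. At each point $\nabla W$ is a convex combination of $\nabla W_T$ and one $\nabla W_\iota$, up to an error $O(1/n)$. Hence $2|\bar\p W|\le1+O(1/n)$ and $\dive W\ge-\frac38-O(1/n)$. We fix $n$ large.
\end{proof}

Let $\lam(t)\ne0$ and $\kappa:=\lam'/\lam$, and define $V(t,z):=\kappa\sqrt\lam\,W(z/\sqrt\lam)$. Since $\p_\lam\cA_\lam=L(z/\sqrt\lam)$ and $R_\lam=\sqrt\lam\,R(z/\sqrt\lam)$, we have $(\p_t+V\cdot\nabla)\cA_\lam=0$. Moreover $|V|\lesssim|\kappa||\lam|^{1/2}$ and $|\nabla V|\lesssim|\kappa|$. If $\kappa>0$, then $2|\bar\p V|\le\frac{11}{10}\kappa$ and $\dive V\ge-\frac25\kappa$.

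\subsection{The velocity in the moving domain}
\begin{prop}\label{prop u}
For $t\in[0,T]\setminus Z$ there is a smooth planar field $u_*$ on $\overline{D(t)}$, equal to $w$ on the wall, whose flow transports $A$. There is $n_0$ such that, for $t$ close to a point $t_0\in Z$ of order $k$,
\begin{equation}\label{strain}
\cN(u_*)\le|t-t_0|^{-n_0},\qquad \Lambda(u_*)+1\le\begin{cases}n_0/(t_0-t),&t<t_0,\\[2pt] \frac74k/(t-t_0),&t>t_0.\end{cases}
\end{equation}
\end{prop}
\begin{proof}
Let $V_j$ be the model field for $\lam_j$, and $\kappa_j=\lam_j'/\lam_j$. Choose smooth cut-offs $\vartheta_j(t,x')\in[0,1]$, supported in $O_j$ and equal to $1$ near $\Sigma_j(t)$ for all $t\in[0,T]$. Define
\begin{equation}\label{ustar}
u_*:=\sum_j\vartheta_j\frac{V_j\circ h_j-\p_th_j}{h_j'}+\Big(1-\sum_j\vartheta_j\Big)\Big(w-\frac{\p_tA+w\cdot\nabla A}{|\nabla A|^2}\nabla A\Big).
\end{equation}
Each of the fields being averaged solves $\p_tA+U\cdot\nabla A=0$ off the sheets, and so does $u_*$. As $A$ is locally Lipschitz, it is constant along the flow. On the wall $\p_tA+w\cdot\nabla A=0$, so $u_*=w$ there.

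Near $t_0$, the derivative $\lam'$ is bounded. By Proposition \ref{prop family}, the terms of \eqref{ustar} that do not contain $V_j$ are then bounded in $C^1$. Conformal maps preserve $|\bar\p V_j|$, and they preserve $\dive V_j$ up to $O(|V_j|)$. Since $|V_j|=o(|\kappa_j|)$ and $\kappa_j\sim k/(t-t_0)$, for $t>t_0$ we obtain
\[
2|\bar\p u_*|\le\Big(\frac{11}{10}+o(1)\Big)\frac k{t-t_0},\qquad-\dive u_*\le\Big(\frac25+o(1)\Big)\frac k{t-t_0}.
\]
Thus $\Lambda(u_*)\le(\frac32+o(1))k/(t-t_0)$. For $t<t_0$ we use only $|\nabla V_j|\lesssim|\kappa_j|$. The bound on $\cN(u_*)$ follows from \eqref{lam} and the boundedness of the derivatives of $W$.
\end{proof}

\section{The small Alfv\'en number limit: a calibrated relative energy}
\subsection{Minimality of the field with sheets}
Fix a time $t$, a compatible Syrovatski\u{\i} potential $A$, and $(B_i,\bM)$ satisfying \eqref{flux}. The field $B_*$ is tangent to the separatrices, and its flux through the wall is determined by $g_t$. So the fields $B_*\mathbf 1_{D_i\times\T}$ satisfy the first identity in \eqref{flux} as well. Consequently
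\begin{equation}\label{sameflux}
\int_{\Om(t)}B_i\cdot\nabla\varphi=\int_{D_i\times\T}B_*\cdot\nabla\varphi\qquad\text{for all Lipschitz }\varphi.
\end{equation}

\begin{prop}[Calibration]\label{prop cal}
Let $M(x')$ be a continuous, symmetric, positive semidefinite $3\times3$ matrix on $\overline{D(t)}$. Suppose that $MB_*$ is planar and curl-free in each cell. Then there is a field $\tilde B$ such that
\begin{equation}\label{cal}
\bM\ge\tilde B\otimes\tilde B\dd x,\qquad\int(\tilde B-B_*)\cdot MB_*=0 .
\end{equation}
In particular $\int M:\mathrm d\bM\ge\int B_*\cdot MB_*$.
\end{prop}
\begin{proof}
In each cell write $MB_*=\nabla\varphi_i$, with $\varphi_i\in C^1(\overline{D_i})$. The two traces of $B_*$ on an arc of $\cG_j$ agree up to sign. So $|MB_*\cdot\mathrm dx'|$ is a well-defined length element on $\cG_j$.

If $D_i$ is adjacent to $\cG_j$, the set $\Upsilon_{ij}:=\p D_i\cap\cG_j$ is a simple path. The function $A-\alpha_j$ has one sign in $D_i$ near this path, so $B_*$ points in one direction along it. Since $M\ge0$, the function $\varphi_i$ is monotone along $\Upsilon_{ij}$, and $|\mathrm d\varphi_i|=|MB_*\cdot\mathrm dx'|$ there.

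We claim that if $F_i:\R\to\R$ is $1$-Lipschitz, then $F_i\circ\varphi_i$ extends continuously to the other three cells $D_l$ adjacent to $\cG_j$, in the form $F_l\circ\varphi_l$ with $F_l$ $1$-Lipschitz. Indeed, $\cG_j$ is a tree. Extend $F_i\circ\varphi_i$ from $\Upsilon_{ij}$ to a continuous function $\psi$ on $\cG_j$ that is constant on each component of $\cG_j\setminus\Upsilon_{ij}$. Then $|\mathrm d\psi|\le|MB_*\cdot\mathrm dx'|$. By the monotonicity of $\varphi_l$,
\[
|\psi(x')-\psi(y')|\le|\varphi_l(x')-\varphi_l(y')|\qquad\text{for }x',y'\in\Upsilon_{lj}.
\]
So $\psi=F_l\circ\varphi_l$ on $\Upsilon_{lj}$ for some $1$-Lipschitz $F_l:\R\to\R$. This proves the claim.

Start from $\varphi_i$ on $D_i$ and apply the claim repeatedly. The separatrices are disjoint and each cuts the domain into four parts, so no cell is reached twice. We obtain a Lipschitz function $\varphi^{(i)}$ on $D(t)$ with
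\[
\nabla\varphi^{(i)}=\sigma_i(x')MB_*,\qquad|\sigma_i|\le1,\qquad\sigma_i=1\text{ in }D_i.
\]
Put $\tilde B:=\sum_i\sigma_iB_i$. By convexity, the matrix inequality in \eqref{flux} holds pointwise for all coefficients in $[-1,1]$. This gives the first part of \eqref{cal}. By \eqref{sameflux},
\[
\int\tilde B\cdot MB_*=\sum_i\int B_i\cdot\nabla\varphi^{(i)}=\sum_i\int_{D_i\times\T}B_*\cdot MB_*,
\]
which is the second part. Finally,
\[
\int M:\mathrm d\bM\ge\int\tilde B\cdot M\tilde B=\int B_*\cdot MB_*+\int(\tilde B-B_*)\cdot M(\tilde B-B_*).\qedhere
\]
\end{proof}

\begin{prop}[Coercivity]\label{prop coer}
We have $\cD\ge0$ and, uniformly for the family of Proposition \ref{prop family},
\[
\|B-B_*\|^2+\int\dd\tr(\bM-B\otimes B)\lesssim\cD+\cD^{1/3}.
\]
\end{prop}
\begin{proof}
Take $M=I$ in Proposition \ref{prop cal}. Then
\[
2\cD=\int\dd\tr(\bM-\tilde B\otimes\tilde B)+\|\tilde B-B_*\|^2\ge0.
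\]
Let $\xi:=\nabla A/|\nabla A|$, which is orthogonal to $B_*$, and let $\bM_a$ be the density of the absolutely continuous part of $\bM$. Then
\[
(B\cdot\xi)^2\le\xi\cdot\bM_a\xi\le\tr(\bM_a-\tilde B\otimes\tilde B)+|\tilde B-B_*|^2,\qquad\text{so}\quad\|B\cdot\xi\|^2\le2\cD.
\]

For $r>0$ let $\eta(a):=\min\{1,\dist(a,\{\alpha_1,\dots,\alpha_N\})/r\}$. The gradient of $A$ and the mass of $\Delta A$ are uniformly bounded. Testing $\Delta A$ with $A-\alpha_j$ truncated at height $r$ therefore gives $\int_{\{\eta(A)<1\}}|\nabla A|^2\lesssim r$.

Normalize the $\varphi^{(i)}$ to be uniformly bounded. The function equal to $\eta(A)\varphi^{(i)}$ in each $D_i$ vanishes on the separatrices, so it is Lipschitz. By \eqref{sameflux} its gradient is orthogonal to $b:=B-B_*$. Hence
\[
\int b\cdot B_*=\int(1-\eta(A))\,b\cdot B_*-\sum_i\int_{D_i\times\T}\varphi^{(i)}\eta'(A)\,B\cdot\nabla A,
\qquad\Big|\int b\cdot B_*\Big|\lesssim r^{1/2}\|b\|+r^{-1/2}\cD^{1/2}.
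\]
We also have $\|b\|^2+\int\mathrm d\tr(\bM-B\otimes B)=2\cD-2\int b\cdot B_*$. Absorb $r^{1/2}\|b\|$ and choose $r=\cD^{1/3}$, or let $r\to0$ if $\cD=0$.
\end{proof}

This also gives the uniqueness asserted in Theorems \ref{thm local} and \ref{thm global}. Given two compatible potentials at the same time, the field of each satisfies \eqref{flux}. So their energies are equal, $\cD=0$, and the fields coincide.

\subsection{Two relative energy inequalities}
\begin{lem}\label{lem rel}
Let $U$ be a smooth planar field equal to $w$ on the wall. Then
\begin{equation}\label{rel}
\ddt K_U\le\int\bS_U:\mathrm d\bM+(\Lambda(U)+1)H_U+C\delta\,\cN(U).
\end{equation}
\end{lem}
\begin{proof}
Let $\psi=U-w$ and $\varphi=\frac12(|U|^2-|w|^2)$. Then $K_U-K_w=\eps^2\int\rho(\varphi-u\cdot\psi)$. Using (a) with these test functions, we see that \eqref{energy} holds for $U$. Its right side equals
\[
\int\bS_U:\mathrm d\bM-\int\nabla U:\big(\eps^2\rho\,v\otimes v\dd x+\mathrm d\bR\big)-\int\dive U\dd P-\eps^2\int\rho\,v\cdot(\p_tU+U\cdot\nabla U)-\nu\fa(u,v),
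\]
where $v=u-U$. The symmetric part of $-\nabla U$ is at most $\frac12\Lambda(U)I$. Also $-(\gamma-1)\dive U\le\Lambda(U)$, since $\gamma\le4$. So the second and third terms together are at most $\Lambda(U)H_U$. The fourth is at most $H_U+\eps^2\cN(U)$, because $\int\rho\le1$. The last is at most $\frac\nu4\fa(U,U)$.
\end{proof}

We use two identities, valid for planar $U$. If $F$ is harmonic, direct computation gives
\begin{equation}\label{curl}
\curl(2\bS_U\nabla^\perp F)=-\Delta U\cdot\nabla F-2\nabla U:\nabla^2F=-\Delta(U\cdot\nabla F).
\end{equation}
If $U=w$ on the wall, $F$ is Lipschitz and $e:=\p_tF+U\cdot\nabla F$ is smooth, a change of variables along the flow of $U$ gives
\begin{equation}\label{dW}
\ddt\frac12\|\nabla F\|^2=\int\nabla^\perp F\cdot\bS_U\nabla^\perp F+\int\nabla F\cdot\nabla e .
\end{equation}

\begin{prop}[Comparison with the sheets]\label{prop sheet}
On $(0,T)\setminus Z$ we have
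\[
\ddt\cE_{u_*}\le(\Lambda(u_*)+1)\cE_{u_*}+C\delta\,\cN(u_*).
\]
\end{prop}
\begin{proof}
The matrix $M:=\Lambda(u_*)I-2\bS_{u_*}$ is positive semidefinite, and $MB_*$ is planar. By \eqref{curl}, in each cell
\[
\curl(MB_*)=\Delta(u_*\cdot\nabla A)=-\p_t\Delta A=0.
\]
Proposition \ref{prop cal} therefore gives
\[
\int\bS_{u_*}:\mathrm d\bM-\int B_*\cdot\bS_{u_*}B_*\le\Lambda(u_*)\cD.
\]
By \eqref{dW} with $e=0$, the second integral is $\ddt\cW$. We conclude by \eqref{rel}.
\end{proof}

By \eqref{rel}, each $K_U$ has locally bounded variation and no upward jumps. From now on we use its left-continuous representative, and at $t=0$ its limit from the right.

\begin{prop}[Comparison with the vacuum]\label{prop vac}
Let $t_0\in Z$ have order $k$ and let $\tau$ be small. For $s\le t$ in $[t_0-\tau,t_0+\tau]\cap[0,T]$ we have
\[
\cE_w(t)\lesssim\cE_w(s)+\tau^{2k}+\delta .
\]
\end{prop}
\begin{proof}
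Define $U$ by \eqref{ustar}, with $A,h_j,V_j$ replaced by $A^v,\fh_j(t,0,\cdot),0$. This field is smooth across $t_0$ and equals $w$ on the wall. It satisfies
\[
\p_tA^v+U\cdot\nabla A^v=e:=\sum_j\vartheta_jf_j',\qquad\|\nabla e\|\lesssim\tau^{k-1}.
\]
Let $B^v:=\nabla^\perp A^v$, $\cW^v:=\frac12\|B^v\|^2$ and $b:=B-B^v$. By \eqref{flux}, $b$ is orthogonal to gradients. Since $B^v$ is a gradient,
\[
\cE^v:=K_U-\cW^v=H_U+\frac12\int\dd\tr(\bM-B\otimes B)+\frac12\|b\|^2 .
\]
As $e$ vanishes on the wall, \eqref{dW} gives $\ddt\cW^v=\int B^v\cdot\bS_UB^v$. By \eqref{curl}, $2\bS_UB^v+\nabla^\perp e$ is a gradient. Hence
\[
\int\bS_U:\mathrm d\bM-\ddt\cW^v=\int\bS_U:\mathrm d(\bM-B\otimes B)+\int b\cdot\bS_Ub-\int b\cdot\nabla^\perp e.
\]
Together with \eqref{rel} this yields $\ddt\cE^v\lesssim\tau^{-1}\cE^v+\tau^{2k-1}+\delta$. Therefore $\cE^v(t)\lesssim\cE^v(s)+\tau^{2k}+\delta$.

It remains to compare $\cE^v$ with $\cE_w$. On $\Sigma_j$ we have $|h_j|^2\le|\lam_j|$ and $|h_j-\fh_j(t,0,\cdot)|\lesssim|\lam|$. So $|A^v-A|\lesssim|f_j|+|\lam|\lesssim\tau^k$ there, and
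\[
0\le2(\cW-\cW^v)=\|\nabla(A-A^v)\|^2=\int(A^v-A)\dd(\Delta A)\lesssim\tau^{2k}.
\]
Finally, for any two fields $U,U'$,
\begin{equation}\label{change}
H_U\le2H_{U'}+\eps^2\|U-U'\|_\infty^2 .
\end{equation}
These bounds give $\cE_w\lesssim\cE^v+\delta$ and $\cE^v\lesssim\cE_w+\tau^{2k}+\delta$, which finishes the proof.
\end{proof}

\subsection{Passing through the changes of topology}
\begin{proof}[Proof of Theorems \ref{thm local} and \ref{thm global}]
Only \eqref{main} remains to be proved. By Proposition \ref{prop coer}, it suffices to show that $\cE_w\lesssim\delta^c$ on $[0,T]$ for some $c>0$. Since $\nabla^\perp A_0$ is a gradient and has the same normal trace as $B_0$, we have $\|B_0\|^2-2\cW(0)=\|B_0-\nabla^\perp A_0\|^2$. So $\cE_w(0)\lesssim\delta$.

Fix $r\in(0,1)$ so small that the intervals $[t_0-r,t_0+r]$, $t_0\in Z$, are disjoint, and that \eqref{strain} and Proposition \ref{prop vac} hold in them. Outside these intervals $\Lambda(u_*)$ and $\cN(u_*)$ are bounded. There, Proposition \ref{prop sheet} and \eqref{change} propagate any bound $\cE_w\lesssim\eta$ with $\eta\ge\delta$.

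Now let $t_0\in Z$ have order $k$. Suppose that $\cE_w\lesssim\eta$ up to time $\max\{t_0-r,0\}$, where $\delta\le\eta\le1$. Let $0<\tau\le r$. Below, $n_1,n_2$ are large exponents that depend only on $n_0$ and $k$, and all intervals are intersected with $[0,T]$.

\emph{Step 1: The sheets close.} If $t_0>0$, then Proposition \ref{prop sheet}, \eqref{strain} and \eqref{change} give
\[
\cE_w\lesssim\tau^{-n_1}\eta\qquad\text{on }[t_0-r,t_0-\tau].
\]

\emph{Step 2: The X-points.} Proposition \ref{prop vac} gives
\[
\cE_w\lesssim\tau^{-n_1}\eta+\tau^{2k}\qquad\text{on }[t_0-\tau,t_0+\tau].
\]

\emph{Step 3: The sheets open.} By \eqref{strain}, the Gronwall factor in Proposition \ref{prop sheet} on $[t_0+\tau,t_0+r]$ is at most $\tau^{-7k/4}$. On this interval, therefore,
\[
\cE_w\lesssim\tau^{-7k/4}\big(\tau^{-n_1}\eta+\tau^{2k}+\tau^{-n_0}\delta\big)\lesssim\tau^{-n_2}\eta+\tau^{k/4}.
\]

Choose $\tau=r\eta^{1/(2n_2)}$. Then $\cE_w\lesssim\eta^{1/2}+\eta^{k/(8n_2)}$ on all of $[t_0-r,t_0+r]$. Since $Z$ is finite, induction over its points completes the proof.
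\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The convergence follows from \eqref{main}. For the lower bound, test the third component of $\curl(B-B_*)$ with $\max\{0,1-\dist(x',\Sigma_j)/r\}$ for small $r$. This gives
\[
2\pi|\lam_j|\lesssim r^{1/2}\|\curl B\|+r^{-1/2}\delta^{\theta/2}.
\]
Take $r=C_1\delta^\theta/\lam_j^2$ with $C_1$ large. Then $\|\curl B\|\gtrsim\lam_j^2\delta^{-\theta/2}$.
\end{proof}

\appendix
\section{Global non-reconnecting solutions}\label{app}
We prove Proposition \ref{prop exist} by the Galerkin method, as for multipolar fluids \cite{NNS}.

\subsubsection*{The case $\nu>0$, $m=3$}
Choose independent smooth fields $e_l$ on $\overline{\Om(0)}$, vanishing on the wall, whose span is $C^3$-dense among such fields. We seek
\[
u_n=w+\sum_{l\le n}c_l(t)\,e_l\circ\Phi_t^{-1}.
\]
Let $Y_n$ be the flow of $u_n$, and define
\[
\rho_n\circ Y_n=\frac{\rho_0}{\det\nabla Y_n},\qquad p_n\circ Y_n=\frac{p_0}{(\det\nabla Y_n)^\gamma},\qquad B_n\circ Y_n=\frac{B_0\cdot\nabla Y_n}{\det\nabla Y_n}.
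\]
We impose the momentum equation tested against $e_l\circ\Phi_t^{-1}$ for $l\le n$. Initially, $u_n-w$ is the $L^2(\rho_0\dd x)$-projection of $u_0-w$. The contraction principle gives a local solution.

Testing with $u_n-w$ gives \eqref{energy} with equality. So $K_w$ is bounded, and $u_n$ is bounded in $L^2_tH^3\subset L^2_tC^{1,1/2}$, uniformly in $n$. Hence $Y_n$ is bounded in $C^{1/2}_tC^{1,1/2}_x$, and its Jacobian is bounded above and below. In particular $\rho_n$ is bounded below and the solution is global.

Along a subsequence $u_n\rightharpoonup u$, and $Y_n$ converges in $C_tC^1_x$ to the flow of $u$. So $\rho_n,p_n,B_n$ converge uniformly. For each $l$, the function $\int\rho_n(u_n-w)\cdot e_l\circ\Phi_t^{-1}$ is bounded in $H^1(0,T)$. Together with the $L^\infty_tL^2$ bound, this shows that $\rho_n(u_n-w)$ converges in $L^2_tH^{-1}$. Pairing it with $u_n-w$ shows that $u_n\to u$ strongly in $L^2$.

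We can now pass to the limit in (a), and in (b) by lower semicontinuity. Property (c) follows by a change of variables, with $B_i$ the restrictions of $B$ to the transported cells.

\subsubsection*{The case $\nu=0$}
Let $\nu\to0$ in the solutions just constructed. The quantities $K_w$ and $\nu\int\fa(u,u)\dd t$ are uniformly bounded, and $p\ge c\rho^\gamma$ with $c$ independent of $\nu$. Along a subsequence, $\rho$, $\rho u$ and $B_i$ converge weakly-$*$ in $L^\infty_tL^\gamma$, $L^\infty_tL^{2\gamma/(\gamma+1)}$ and $L^\infty_tL^2$ respectively.

The limit of the momenta vanishes where the limit density vanishes, and we denote it by $\rho u$. Define $P$, $\bM$ and $\eps^2\rho u\otimes u+\bR$ to be the weak-$*$ limits, as measures, of $p$, $B\otimes B$ and $\eps^2\rho u\otimes u$. Convexity gives $\bR\ge0$ and preserves the inequality in \eqref{flux}. The viscous term in (a) tends to zero, and $-\nu\fa(u,u-w)\le\frac\nu4\fa(w,w)\to0$. All the other terms in (a), (b) and (c) are linear in the converging quantities. \qed

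\end{document}
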